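# Multibump solutions of periodic Schrödinger equations without nondegeneracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Constructions of multibump solutions of $-\Delta u+Vu=u^p$ with periodic $V$ rest on nondegeneracy hypotheses that can rarely be checked. We prove that in dimension one the hypothesis of Coti Zelati and Rabinowitz holds for every nonconstant $V$. In any dimension $N$ we prove that positive $k$-bump solutions exist for all $k>N$, unless the ground states sweep out all of $\mathbb R^N$, as they do for constant $V$. We also show that the energies of the positive solutions always form a well-ordered set.

## 1. Introduction

Let $V>0$ be Hölder continuous and periodic under $\Gamma=\mathbb Z^N$. Let $p>1$, with $p<\frac{N+2}{N-2}$ if $N\ge3$. We study
$$-\Delta u+V(x)u=u^p,\qquad 0<u\in H^1(\mathbb R^N).\tag{1}$$
Put $T=-\Delta+V$ and give $H^1$ the scalar product $\langle u,v\rangle=\int(\nabla u\cdot\nabla v+Vuv)$. The set $\mathcal P$ of solutions of (1) is the set of nonzero critical points of
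$$J(u)=\tfrac12\|u\|^2-\tfrac1{p+1}\int u_+^{p+1}.$$
Let $c_0=\min_{\mathcal P}J$, and let $X=\{u\in\mathcal P:J(u)=c_0\}$ be the set of ground states. The barycenter of $u\in X$ is $\beta(u)=\int xu^2/\int u^2$. For $\mathbf u\in X^k$ and $w\in H^1$ set
$$d(\mathbf u)=\min_{i\ne j}|\beta(u_i)-\beta(u_j)|,\qquad \varrho_k(w)=\inf_{\mathbf u\in X^k}\Big(\Big\|w-\sum_iu_i\Big\|+\frac1{d(\mathbf u)}\Big),$$
with $1/d=0$ if $k=1$. We say that (1) **has $k$-bump solutions** if $\inf_{\mathcal P}\varrho_k=0$. This means that there are solutions arbitrarily close to sums of $k$ arbitrarily distant ground states.

For constant $V$ the positive solution is unique up to translation, so there are no $k$-bump solutions with $k\ge2$. The basic question is whether they exist as soon as $V$ is nonconstant.

### Previous results

Following Séré [S], Coti Zelati and Rabinowitz [CR1, CR2] constructed multibump solutions under this hypothesis:

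**(CR)** For some $\alpha>0$, the equation $-\Delta u+Vu=|u|^{p-1}u$ has only finitely many solutions of energy at most $c_0+\alpha$, modulo $\Gamma$.

Later work uses weaker hypotheses, such as isolatedness of a solution [AW], or global conditions on the solution set or on the stable and unstable manifolds [MNT, MR]. Such conditions have been verified in perturbative regimes, for example by Melnikov's method [BB], for generic coefficients [ACM], and for special potentials. Unconditional multiplicity theorems such as [SW] do not exclude that all the solutions found lie in one continuum of ground states.

Ackermann and Dancer [AD] proved that $\mathcal P$ is locally a real analytic set, and deduced that $J(\mathcal P)$ is discrete below $2c_0$. Using [A], they obtained a compact isolated set of ground states for reflection symmetric potentials satisfying an integral sign condition. They expected such a set to suffice for building multibump solutions. To my knowledge, the basic question has remained open even for $N=1$.

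### New results

**Theorem A (rigidity in dimension one).** *Let $V,a$ be positive, continuous, $1$-periodic functions on $\mathbb R$, let $p>1$, and let $\mathcal G$ be the Green function of $-d^2/dx^2+V$. If*
$$-u''+V(x)u=a(x)u^p$$
*has a positive $H^1$ solution that is not isolated among such solutions, then $a(x)\mathcal G(x,x)^{(p+3)/2}$ is constant. For $a\equiv1$ this means that $V$ is constant. For $V\equiv1$ it means that $a$ is constant.*

The condition is sharp, because when it holds a change of variables makes the equation autonomous. In dynamical terms, every nonconstant positive periodic coefficient $a$ splits the homoclinic loop of the Duffing equation $u''=u-a(t)u^p$, whatever its amplitude or frequency.

**Theorem B (all dimensions).** *At least one of the following holds.*

1. *Equation (1) has $k$-bump solutions for every $k>N$. In particular, it has positive solutions of arbitrarily large energy.*
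2. *The ground states slide: $\beta(X)=\mathbb R^N$, $\dim X\ge N$, and $H_*(X;\mathbb F)$ is finite dimensional for every field $\mathbb F$.*

Thus multibump solutions exist as soon as one point of $\mathbb R^N$ is not the barycenter of a ground state. The set $X$ may be singular, connected and unbounded. A compact isolated set of ground states makes $H_0(X)$ infinite dimensional, so the theorem confirms the expectation of [AD] as a special case.

**Theorem C (all energies).** *For every $c\in\mathbb R$ there are $\varepsilon>0$ and $\theta\in(0,1)$ such that*
$$\|\nabla J(u)\|\ge (J(u)-c)^\theta\qquad\text{whenever }c<J(u)<c+\varepsilon .$$
*The set $J(\mathcal P)$ is well ordered, and each level set of $J$ in $\mathcal P$ is compact modulo $\Gamma$. Every trajectory of $\dot u=-\nabla J(u)$ along which $J$ is bounded below converges in $H^1$.*

Together these theorems answer the question in dimension one.

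**Corollary D.** *For $N=1$ the following are equivalent: $V$ is nonconstant; (CR) holds; equation (1) has $k$-bump solutions for every $k\ge2$. In that case each energy level contains finitely many positive solutions modulo $\mathbb Z$.*

They also cover the cubic equation in sinusoidal optical lattices, with no smallness or largeness assumption.

**Corollary E.** *Let $p=3$ and $N\le3$. Write $x=(x',x'')\in\mathbb R^l\times\mathbb R^{N-l}$ with $1\le l\le N$, and suppose that*
$$V(x)=V_0(x'')-\sum_{n\in\mathbb Z^l\setminus\{0\}}V_n(x'')\cos(2\pi n\cdot x'),$$
*where the sum is finite and the continuous functions $V_n\ge0$, $n\neq0$, are not all zero. Then (1) has $k$-bump solutions for every $k>N$.*

For $N\ge2$ I do not prove that sliding forces $V$ to be constant. That case remains open.

Theorem A is proved in Section 2, which is independent of the rest. Theorem C is proved in Section 4, Theorem B in Sections 5 and 6, and the corollaries in Section 7. Auxiliary notation is local to each section.

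## 2. Proof of Theorem A

We continue a curve of homoclinic solutions to complex values of its parameter. Ushiki [U] used complexification to exclude saddle connections of entire maps. Here complex solutions can blow up in finite time, and the main task is to control this.

### 2.1 Normal form

Let $\psi_\pm>0$ be the Floquet solutions of $\psi''=V\psi$. They satisfy $\psi_\pm(x+1)=e^{\pm\lambda}\psi_\pm(x)$ with $\lambda>0$, and we normalize them by $\psi_+'\psi_--\psi_+\psi_-'=2$. Put
$$\sigma^2=\psi_+\psi_-=2\mathcal G(x,x),\qquad s=\tfrac12\log(\psi_+/\psi_-),\qquad u(x)=\sigma(x)v(s).$$
Then $ds/dx=\sigma^{-2}$ and $V\sigma=\sigma''+\sigma^{-3}$. The equation becomes
$$v''=v-b(s)v^p,\qquad b=a\sigma^{p+3},\tag{2}$$
where $b$ is positive, continuous and $\lambda$-periodic. We must show that $b$ is constant. If $a\equiv1$, this makes $\sigma$, and hence $V$, constant.

Put $q=p-1$ and $w=v^q$. Then
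$$\frac1q\Big(\frac{w'}w\Big)'+\frac1{q^2}\Big(\frac{w'}w\Big)^2=1-bw.\tag{3}$$
In this section a *solution* is a solution of (3) on a real interval, with values in $\mathbb C\setminus\{0\}$. Any continuous branch $v=w^{1/q}$ satisfies $v''=(1-bw)v$.

For $|z|e^{qs}$ small, the contraction principle gives a solution close to $1$ of
$$h(s)=1-\frac z2\int_{-\infty}^s(1-e^{-2(s-t)})\,b(t)e^{qt}h(t)^p\,dt .$$
Then $ze^{qs}h^q$ solves (3) for $z\ne0$. Arguing in the same way at $+\infty$, we obtain two families
$$w_-(s,z)=ze^{qs}\big(1+O(ze^{qs})\big),\qquad w_+(s,\zeta)=\zeta e^{-qs}\big(1+O(\zeta e^{-qs})\big).\tag{4}$$
They are holomorphic in the parameter and real for real parameter. For positive parameters they describe the positive branches of the local unstable and stable manifolds of (2).

A *homoclinic with parameters $(z,\zeta)$* is a solution on $\mathbb R$ that equals $w_-(\cdot,z)$ near $-\infty$ and $w_+(\cdot,\zeta)$ near $+\infty$. Either parameter determines it. Translation by $\lambda$ acts by
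$$(z,\zeta)\mapsto(\mu z,\zeta/\mu),\qquad \mu=e^{q\lambda}.\tag{5}$$

Near the parameters $(z_*,\zeta_*)$ of a given homoclinic, the parameters of homoclinics are exactly the solutions of
$$\zeta=g(z),\qquad D(z)=0,\tag{6}$$
where $g$ and $D$ are holomorphic. Indeed, fix $S$ so large that $\partial_\zeta w_+(S,\zeta_*)\ne0$. Matching the values at $S$ defines $g$, and matching the derivatives defines $D$.

### 2.2 Crossing homoclinics

Call a homoclinic *crossing* if $\operatorname{Im}z>0>\operatorname{Im}\zeta$ and $\operatorname{Im}w$ has exactly one zero. Let $\mathbb H$ be the upper half-plane, and let $\Omega\subset\mathbb H$ be the set of parameters $z$ of crossing homoclinics.

**Lemma 2.1.** *If (2) has a nonisolated positive $H^1$ solution, then $\Omega$ has nonempty interior.*

*Proof.* The positive $H^1$ solutions correspond homeomorphically to a set of parameters in $(0,\infty)^2$. This set is closed in $(0,\infty)^2$, because $v''\le v$ gives local bounds and a nontrivial nonnegative solution of (2) is positive.

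By (6), its nonisolated points form a closed one-dimensional submanifold on which $z$ is a local coordinate. A component of this submanifold is therefore noncompact, so $\log z$ or $\log\zeta$ maps it onto an unbounded interval. By (5), every positive solution has a translate on this component. In particular, a ground state $v_*$ of (2) is nonisolated, and $D\equiv0$ near its parameter $z_*$.

Let $w(\cdot,z)$ be the resulting holomorphic family of homoclinics, and put $\psi=\partial_z\log w(\cdot,z_*)$. Then $v_*\psi$ is a nonzero $L^2$ solution of the linearized equation. A ground state has Morse index one, so Sturm's theorem shows that $\psi$ has exactly one zero, which is simple.

The limits of $\psi$ at $-\infty$ and $+\infty$ are $1/z_*$ and $g'(z_*)/\zeta_*$. The second is nonzero, since otherwise $\psi$ would vanish near $+\infty$. Hence it is negative. As $z\to z_*$ in $\mathbb H$,
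$$\frac{\arg w(\cdot,z)}{\operatorname{Im}z}\to\psi$$
uniformly on $\mathbb R$ and in $C^1_{\rm loc}$. So $w(\cdot,z)$ is crossing for all $z\in\mathbb H$ near $z_*$. ∎

For a solution write $r=|v|$, $\phi=\arg w$ and $y=\operatorname{Im}(1/w)=-r^{-q}\sin\phi$. Multiplying $v''=(1-bw)v$ by $\bar v$ gives
$$(r^2\phi')'=-qb\,r^{p+1}\sin\phi,\qquad (rr')'=|v'|^2+r^2-b\,r^{p+1}\cos\phi.\tag{7}$$
Where $y\ne0$, define
$$\Xi=-\frac{r^2y'}{qy}=rr'-\frac1q r^2\phi'\cot\phi .$$
When we differentiate $\Xi$ using (7), the coefficient $b$ cancels:
$$\Xi'=|v'|^2+r^2+\frac{r^2\phi'^2}{q\sin^2\phi}.\tag{8}$$
In particular, with $C$ depending only on $q$,
$$\Xi^2\le Cr^2\,\Xi',\qquad |\Xi|\le C\,\Xi'.\tag{9}$$

For a crossing homoclinic, $\Xi\to0$ at $\pm\infty$. So $\Xi>0$ to the left of the zero of $y$, where $y<0$, and $\Xi<0$ to the right, where $y>0$. Therefore
$$\operatorname{Im}(1/w)\ \text{ is increasing on }\mathbb R\text{ for every crossing homoclinic.}\tag{10}$$

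**Lemma 2.2.** *For every $z\in\mathbb H$, the solution $w_-(\cdot,z)$ continues past a finite first point at which it is real. At that point $w>0$ and $\phi'<0$.*

*Proof.* Let $(-\infty,s_0)$ be the maximal interval on which the solution exists and $0<\phi<\pi$. By (7), $r^2\phi'$ is negative and decreasing there. So $\phi$ decreases to a limit $\phi_0\in[0,\pi)$.

Take $v=re^{i\phi/q}$, $\alpha=\phi_0/q+\phi_0/2$ and $F=\operatorname{Re}(e^{-i\alpha}v)$. Then
$$F=r\cos(\phi/q-\alpha),\qquad F''=F-br^p\cos(\phi+\phi/q-\alpha).$$
Both cosines tend to $\cos(\phi_0/2)>0$. So near $s_0$ the function $F$ is comparable to $r$, and $F''\le F-cF^p$ for some $c>0$.

Suppose $s_0=\infty$. Test this inequality with translates of $\eta=\eta_0^{2p/(p-1)}$, where $\eta_0\ge0$ is a smooth cutoff. This gives
$$c\int F^p\eta\le\int F(\eta+|\eta''|)\le C\Big(\int F^p\eta\Big)^{1/p}.$$
So $\int_s^{s+1}r$ is bounded for large $s$, and $\int^\infty r^{-2}=\infty$ by Jensen's inequality. Since $r^2\phi'$ stays below a negative constant, $\phi\to-\infty$, a contradiction.

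Thus $s_0<\infty$. As $F''$ is bounded above, $F$ and $r$ are bounded near $s_0$. So $v$ extends to $s_0$ in $C^1$. Moreover $v(s_0)\ne0$, because $\operatorname{Im}(\bar vv')=r^2\phi'/q$ has a negative limit. The solution therefore continues past $s_0$, and maximality gives $\phi_0=0$. ∎

**Lemma 2.3.** *The set $\Omega$ is closed in $\mathbb H$, and $\zeta$ depends continuously on $z\in\Omega$.*

*Proof.* Let $w_n$ be crossing homoclinics with $z_n\to z\in\mathbb H$, and let $w=w_-(\cdot,z)$. By Lemma 2.2, $w$ continues to a point $s_1$ just after its first crossing of the real axis, with $y(s_1)>0$. By continuous dependence, $y_n(s_1)\ge c>0$ for large $n$, and $\Xi_n(s_1)$ is bounded.

On $[s_1,\infty)$ we thus have $y_n\ge c$ and $\Xi_n<0$. By (8) and (9),
$$\int_s^\infty(|v_n'|^2+r_n^2)\le|\Xi_n(s)|\le Ce^{-c's}\qquad(s\ge s_1).\tag{11}$$
So the $w_n$ are bounded and decay exponentially on $[s_1,\infty)$, uniformly in $n$. A subsequence of $v_n$ converges in $C^1_{\rm loc}[s_1,\infty)$ to a function $v$ with $v(s_1)\ne0$ and $|v''|\le C|v|$. Such a function vanishes on no interval.

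By (9), $(1/|\Xi_n|)'\ge C^{-1}r_n^{-2}$. Hence, for every $S>s_1$,
$$\int_{s_1}^Sr_n^{-2}\le \frac C{|\Xi_n(S)|}\le C\Big(\int_S^\infty r_n^2\Big)^{-1}.$$
The right side is bounded in $n$. By Fatou's lemma $|v|^{-2}$ is locally integrable, so the $C^1$ function $v$ has no zeros. Thus $w$ exists on all of $\mathbb R$, the whole sequence $w_n$ converges to it locally, and $y\ge c$ on $[s_1,\infty)$.

Each $v_n$ is a decaying solution of $v''=(1-bw_n)v$, and $bw_n$ decays exponentially, uniformly in $n$. So $w_n'/w_n=-q+O(e^{-c''s})$ on a fixed half-line, uniformly in $n$. It follows that $\zeta_n=\lim_{s\to\infty}e^{qs}w_n(s)$ converges to some $\zeta\ne0$, and that $w=w_+(\cdot,\zeta)$ near $+\infty$. If $\zeta$ were real, $w$ would be real. So $\operatorname{Im}\zeta<0$, and $w$ is crossing. ∎

### 2.3 Conclusion

The zero of $\operatorname{Im}w$ is simple by Lemma 2.2, so a homoclinic with parameters close to those of a crossing one is also crossing. With Lemma 2.3, this shows that near each of its points $\Omega$ is the zero set of the function $D$ in (6). Hence the interior of $\Omega$ is closed in $\mathbb H$, and Lemma 2.1 gives $\Omega=\mathbb H$.

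The same argument applies to $\overline{w(-s)}$, with coefficient $b(-s)$. It shows that every $\zeta$ in the lower half-plane occurs. So $z\mapsto1/\zeta$ is a holomorphic automorphism of $\mathbb H$. By (5) it commutes with $z\mapsto\mu z$. Therefore $\zeta=\kappa/z$ for some $\kappa>0$.

Fix $s$ and consider $Z(s,z)=1/w(s,z)$, which is holomorphic in $z\in\mathbb H$. Let $z$ tend to a point $z_0\in\mathbb R\setminus\{0\}$. Choose $S>|s|$ so large that (4) applies at $-S$ and at $S$ for parameters near $(z_0,\kappa/z_0)$. Then $\operatorname{Im}Z(\pm S,z)\to0$, and (10) gives $\operatorname{Im}Z(s,z)\to0$.

By Schwarz reflection, $Z(s,\cdot)$ extends holomorphically to $\mathbb C\setminus\{0\}$. By (4) it has simple poles at $0$ and $\infty$, so
$$Z(s,z)=t^{-1}+B(s)+t/\kappa,\qquad t=ze^{qs},$$
for a function $B\in C^2(\mathbb R)$. In terms of $Z$, equation (3) reads
$$(q+1)Z'^2=Z\,(qZ''+q^2Z-q^2b).$$
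Comparing the coefficients of $t^{-1}$ and of $t/\kappa$ gives the two equations
$$\mp2q(q+1)B'=qB''+q^2(q+2)B-q^2b .$$
Hence $B'=0$, and $b=(q+2)B$ is constant. This proves Theorem A. ∎

## 3. Preliminaries in dimension $N$

We use three known facts. The first two are standard; see [CR2, AW, SW].

**(F1)** If $J(u_n)\to c$ and $\nabla J(u_n)\to0$, then along a subsequence
$$u_n-\sum_{i=1}^mU_i(\cdot-a_n^i)\to0\ \text{ in }H^1,\qquad U_i\in\mathcal P,\quad a^i_n\in\Gamma,\quad |a_n^i-a_n^j|\to\infty\ \ (i\ne j),\tag{12}$$
where $m\ge0$ and $c=\sum J(U_i)$.

**(F2)** We have $c_0>0$, and $X/\Gamma$ is nonempty and compact. Ground states minimize $\|u\|/\|u\|_{p+1}$. If $u\ne0$ and $DJ(u)u=0$, then $J(u)\ge c_0$.

**(F3)** ([AD, Theorem 2.3, Corollary 2.4, Lemma 3.1, Theorem 3.2 and its proof].) Every $U\in\mathcal P$ decays exponentially. The Banach space
$$Y=\{v\in H^1\cap C^1_b:\ \sup|v|/U<\infty\}$$
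does not depend on $U$, and the topologies of $Y$ and $H^1$ agree on $\mathcal P$. The kernel of $D^2J(U)$ in $H^1$ lies in $Y$. Near $U$, the map $\nabla J(u)=u-T^{-1}u_+^p$ is a real analytic Fredholm map of index zero from $Y$ to $Y$. The set $\mathcal P$ is locally homeomorphic to a finite dimensional real analytic set, and $J$ is locally constant on it.

Consequently $\beta$ is uniformly continuous on $X$. Also $X/\Gamma$ is compact, finite dimensional and locally contractible, so it is an absolute neighborhood retract (ANR). Lifting a neighborhood retraction from $(H^1\setminus\{0\})/\Gamma$ gives a $\Gamma$-equivariant retraction $\mathsf r$ of a uniform neighborhood of $X$ onto $X$.

## 4. Proof of Theorem C

For constant $V$, the attraction between positive bumps is known to force convergence of parabolic flows; see [BJP]. Here the bumps may be degenerate. We need a Łojasiewicz–Simon inequality whose error is smaller than their interaction.

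**Lemma 4.1.** *Let $U\in\mathcal P$. There are $C$ and $\gamma\in(1,2]$ such that, if $v$ is sufficiently close to $U$ in $H^1$ and $g=Tv-v_+^p$ satisfies $\|g\|_2\le1$, then*
$$|J(v)-J(U)|\le C\|g\|_2^2+C\Big(\int|gv|\Big)^\gamma .$$

*Proof.* Let $P$ be the orthogonal projection onto $\mathcal K=\ker D^2J(U)$. By (F3) and the implicit function theorem, there is an analytic map $z\mapsto U_z\in Y$, defined for small $z\in\mathcal K$, with
$$P(U_z-U)=z,\qquad (1-P)\nabla J(U_z)=0 .$$
By the definition of $Y$, the function $U_z$ is comparable to $U$, and $e=\partial_{z_j}U_z$ satisfies $|e|\le CU_z$. The function $\Phi(z)=J(U_z)$ has the analytic gradient $P\nabla J(U_z)$. Łojasiewicz's inequality gives $|\Phi(z)-\Phi(0)|\le C|\nabla\Phi(z)|^\gamma$ for some $\gamma\in(1,2]$.

Take $z=P(v-U)$ and $h=v-U_z\in\mathcal K^\perp$. Since $J\in C^2(H^1)$ and $D^2J(U)$ is invertible on $\mathcal K^\perp$, we have $\|h\|\le C\|g\|_2$. Since $DJ(U_z)h=0$, we have $J(v)=\Phi(z)+O(\|h\|^2)$.

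Differentiating the equation for $U_z$ gives $D^2J(U_z)[e,h]=0$. Hence
$$\partial_j\Phi(z)=\int ge+\int\big(v_+^p-U_z^p-pU_z^{p-1}h\big)e .$$
The last integrand is bounded in absolute value by $C(U_z^{p-1}h^2+|h|^{p+1})$, as one sees by treating $|h|\le U_z/2$ and $|h|>U_z/2$ separately. Also $|e|\le C(|v|+|h|)$. So $|\nabla\Phi(z)|\le C\int|gv|+C\|g\|_2^2$, and the lemma follows. ∎

**Proposition 4.2.** *Let $(u_n)$ satisfy (12) with $m\ge1$, and put $c=\sum J(U_i)$. There are $C$ and $\gamma>1$ such that, for large $n$,*
$$J(u_n)\le c+C\|\nabla J(u_n)\|^\gamma .$$
*The inequality is strict if $m\ge2$.*

*Proof.* We omit the index $n$. Write $\varphi_i=U_i(\cdot-a^i)$ and $\delta=\|\nabla J(u)\|$, so that $\delta\to0$.

*Step 1: smoothing.* The map $u\mapsto T^{-1}u_+^p=u-\nabla J(u)$ is Lipschitz on bounded subsets of $H^1$. A fixed number of iterations therefore changes $u$ by $O(\delta)$, changes $J(u)$ by $O(\delta^2)$, and leaves a gradient of size $O(\delta)$. By the subcritical elliptic bootstrap, we may thus assume that $u\ge0$, that $u$ is bounded in $C_b^1$, and that $\|\nabla J(u)\|\le C\delta$.

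Put $f=u^p$ and $\tilde u=T^{-1}f$. Then
$$\|f-\tilde u^p\|_2\le C\delta,\qquad J(\tilde u)=J(u)+O(\delta^2),\qquad f-\sum\varphi_i^p\to0\ \text{ in }L^2\cap L^\infty .$$

*Step 2: an optimal decomposition.* Let $\eta\to0$ so slowly that the sets $\{\varphi_i>\eta/2\}$ are disjoint and $\|f-\sum\varphi_i^p\|_\infty\le\eta^p$. Put $B_i=\{\varphi_i>\eta\}$. Call a decomposition $f=\sum f_i$ admissible if $f_i\ge0$ and $f_i=f$ on $B_i$. For such a decomposition,
$$|f_i-\varphi_i^p|\le\Big|f-\sum_j\varphi_j^p\Big|+\sum_j\varphi_j^p\,1_{\mathbb R^N\setminus B_j}.$$
So $v_i=T^{-1}f_i>0$ satisfies $\|v_i-\varphi_i\|\to0$ and $\|v_i-\varphi_i\|_\infty\le C\eta^p$. In particular $v_i>v_j$ on $B_i$ for $j\ne i$.

Choose an admissible decomposition that maximizes $\sum\int f_iT^{-1}f_i$. It exists because the admissible set is weakly compact in $L^2$, while the $v_i$ lie in a compact subset of $L^2$, being bounded in $H^2$ and dominated by $\tilde u$.

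Put $M=\max_iv_i$ and $S=\tilde u-M$, so that $0\le S\le(m-1)M$. Assigning $f$ at each point to an index with $v_i=M$ is admissible. The first order condition at the maximum, in the direction of this decomposition, gives $\sum\int f_i(M-v_i)\le0$. Hence
$$f_i=0\quad\text{a.e. on }\{v_i<M\}.\tag{13}$$

*Step 3: the interaction.* Define
$$I=\sum_{i<j}\langle v_i,v_j\rangle,\qquad \Psi=\int M^pS,\qquad Q=\int M^{p-1}S^2 .$$
Then $I\to0$, and $I>0$ if $m\ge2$. By (13), $2I=\int fS$.

Let $h=\min(v_i,v_j)$. Since $\langle h,\max(v_i,v_j)\rangle=\langle v_i,v_j\rangle$,
$$\|h\|^2+\langle v_i,v_j\rangle=\langle h,v_i+v_j\rangle=\int h(f_i+f_j)\le2\langle v_i,v_j\rangle .$$
As $S\le\sum_{i<j}\min(v_i,v_j)$, we get $\|S\|_2^2\le CI$. Step 2 also gives $\|S\|_\infty\to0$. From $2I=\int fS$ we now obtain
$$|2I-\Psi|\le C\delta\sqrt I+CQ.\tag{14}$$
For every $\tau>0$, splitting the integral at $M=\tau$ gives
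$$Q\le\tau^{p-1}\|S\|_2^2+\tau^{-1}\|S\|_\infty\Psi .$$
So $Q=o(1)(I+\Psi)$. With (14), this yields
$$\Psi\le C(I+\delta^2),\qquad Q=o(1)(I+\delta^2).\tag{15}$$

*Step 4: the energy.* By convexity, $\tilde u^{p+1}-\sum v_i^{p+1}\ge(p+1)M^pS-S^{p+1}$. Hence
$$J(\tilde u)\le\sum J(v_i)+I-\Psi+CQ\le\sum J(v_i)-I+C\delta\sqrt I+CQ .$$

The function $g_i=Tv_i-v_i^p=f_i-v_i^p$ satisfies
$$|g_i|\le|f-\tilde u^p|+CM^{p-1}S .$$
Indeed, where $v_i$ is the unique maximum, $f_i=f$ by (13). Where $v_i<M$, we have $f_i=0$ and $v_i\le S$. Where the maximum is attained twice, $M\le S$.

Thus $\|g_i\|_2^2\le C(\delta^2+Q)$ and $\int|g_i|v_i\le C(\delta+\Psi)$. Apply Lemma 4.1 to the translate of each $v_i$ near $U_i$, and use (15):
$$J(u)\le c-I+C\big(\delta^2+\delta\sqrt I+Q+(\delta+\Psi)^\gamma\big)\le c-\tfrac12I+C\delta^\gamma .\qquad∎$$

*Proof of Theorem C.* If the inequality fails, there are $u_n$ with $J(u_n)\downarrow c$ and $\|\nabla J(u_n)\|<(J(u_n)-c)^{1-1/n}$. By (F1) and Proposition 4.2, a subsequence satisfies $J(u_n)-c\le C\|\nabla J(u_n)\|^\gamma$ with $\gamma>1$. (If $m=0$, then $u_n\to0$ and this holds with $\gamma=2$.) This is a contradiction.

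So for every $c$, some interval $(c,c+\varepsilon)$ contains no critical value. Hence $J(\mathcal P)$ is well ordered. For a sequence in $\mathcal P$ of constant energy, the strict inequality in Proposition 4.2 forces $m=1$ in (12), which gives compactness modulo $\Gamma$.

Finally, a trajectory along which $J$ is bounded below exists for all positive times. If it is nonconstant and $J\downarrow c$, then eventually $-\frac d{dt}(J-c)^{1-\theta}\ge(1-\theta)\|\dot u\|$. So it has finite length and converges. ∎

## 5. A topological consequence of the absence of $k$-bump solutions

Let $\Delta_R=\{\mathbf u\in X^k:d(\mathbf u)<R\}$. Homology has coefficients in a field.

**Proposition 5.1.** *Let $k\ge2$, and suppose that (1) has no $k$-bump solutions. Then*
$$\text{for every }R\text{ there is }R'>R\text{ such that }H_*(X^k,\Delta_R)\to H_*(X^k,\Delta_{R'})\text{ is zero.}\tag{16}$$

*Proof.* It suffices to treat large $R$. Write $\varrho=\varrho_k$, which is $1$-Lipschitz. Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $B(0,\frac14)$ and supported in $B(0,\frac12)$, such that $\sqrt{1-\chi^2}$ is smooth.

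Fix $\kappa>0$ so small that ground states at distance at most $\kappa$ have barycenters at distance at most $1$. Step 4 imposes one more smallness condition on $\kappa$, depending only on $k$ and the Sobolev constant. Let $r_0<\min(\kappa,\inf_{\mathcal P}\varrho)$ be a small positive number.

*Step 1: a barrier.* By Proposition 4.2 and (F2), the following holds if $r_0$ is small. Every $U\in\mathcal P$ has $\|U\|>2r_0$. If $\varrho_j(U)\le2r_0$ with $1\le j\le k$, then $J(U)\le jc_0$, strictly if $j\ge2$.

Consider a Palais–Smale sequence at level $kc_0$ in $\{\varrho\le r_0\}$, with profiles $U_l$ as in (12). Taking weak limits of translates shows that $\varrho_{k_l}(U_l)\le2r_0$ for integers $k_l\ge1$ with $\sum k_l\le k$. Since $\sum J(U_l)=kc_0$, there are exactly $k$ profiles and all are ground states. So $\varrho\to0$ along the sequence. Hence there is $\varepsilon\in(0,c_0)$ such that
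$$\|\nabla J(w)\|\ge\varepsilon\qquad\text{if }\ r_0/2\le\varrho(w)\le r_0\ \text{ and }\ |J(w)-kc_0|\le\varepsilon.\tag{17}$$

*Step 2: recovering the bumps.* Put $m_w(y)=\|w\|_{L^2(B(y,1))}$. Choose $\eta,L>0$ such that every $u\in X$ satisfies $m_u(\beta(u))>3\eta$, and $m_u<\eta/k$ outside $B(\beta(u),L)$.

Suppose that $\|w-\sum u_i\|+1/d(\mathbf u)<r_0$. For small $r_0$, the function $(m_w-2\eta)_+$ is a sum of $k$ nonzero pieces. They are supported in the closed balls of radius $L$ about the $\beta(u_i)$, and these balls are more than $2L$ apart. Up to order, the centers of mass $y_i$ of the pieces depend only on $w$, and they do so continuously.

Put $w_i=\chi((\cdot-y_i)/L')\,w$. Take $L'$ large and then $r_0$ small. Then $\mathsf r$ is defined on the segment from $u_i$ to $w_i$ and maps it into the $\kappa$-ball about $u_i$. We obtain a continuous map
$$\Pi:\{\varrho<r_0\}\to\{\mathbf u\in X^k:d(\mathbf u)>0\}/\mathfrak S_k,\qquad \Pi(w)=\{\mathsf r(w_1),\dots,\mathsf r(w_k)\},$$
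where $\mathfrak S_k$ is the symmetric group. It satisfies $\|w-\sum\mathsf r(w_i)\|\le(k+1)\kappa$. From now on $r_0$ and $\varepsilon$ are fixed.

*Step 3: deforming a test family.* Let $K=[1-\tau,1+\tau]^k$, and define $\iota(\mathbf u,\mathbf t)=\sum t_iu_i$ on $X^k\times K$. For $a_i\ge0$ we have (cf. [CP])
$$\Big(\sum a_i\Big)^{p+1}\ge\sum a_i^{p+1}+p\sum_{i\ne j}a_i^pa_j .$$
To see this, normalize $\sum a_i=1$ and add the inequalities $a_i\ge a_i^{p+1}+pa_i^p(1-a_i)$. Since $\int u_i^pu_j=\langle u_i,u_j\rangle$, it follows that
$$J(\iota(\mathbf u,\mathbf t))\le\sum J(t_iu_i)+\sum_{i\ne j}\Big(\frac12t_it_j-\frac p{p+1}t_i^pt_j\Big)\langle u_i,u_j\rangle .$$
For small $\tau$ the coefficients in parentheses are negative. Put
$$Z=\{d\ge R-1\}\times K,\qquad Z_0=\{(\mathbf u,\mathbf t)\in Z:\ d(\mathbf u)<R\ \text{ or }\ \mathbf t\in\partial K\}.$$
For $\tau$ small and $R$ large, we have $\varrho\circ\iota<r_0/2$ and $J\circ\iota\le kc_0$ on $Z$. By compactness of $X/\Gamma$, we also have $J\circ\iota\le kc_0-\varepsilon_1$ on $Z_0$ for some $\varepsilon_1>0$. We may assume that $\varepsilon_1<\min(\varepsilon,\varepsilon r_0/2)$.

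Run the negative gradient flow from $\iota(Z)$, and stop each trajectory as soon as $J\le kc_0-\varepsilon_1$. By (17), passing from $\varrho=r_0/2$ to $\varrho=r_0$ costs energy at least $\varepsilon r_0/2$. So the trajectories stay in $\{\varrho<r_0\}$.

Each trajectory stops in finite time, since otherwise Theorem C would give a limit in $\mathcal P\cap\{\varrho\le r_0\}$, which is empty. The stopping time is continuous because $J$ decreases strictly. We get a homotopy $h_s:Z\to\{\varrho<r_0\}$, $0\le s\le1$, with
$$h_0=\iota,\qquad h_s=\iota\ \text{ on }Z_0,\qquad J\circ h_1\le kc_0-\varepsilon_1 .$$

Lift $\Pi\circ h_s$ to $\pi_s:Z\to X^k$, starting from the natural labeling at $s=0$. Using the segments in Step 2, extend the homotopy to $s\in[-1,0]$, with $h_s=\iota$ there and $\pi_{-1}(\mathbf u,\mathbf t)=\mathbf u$. For all $s$ we have $\|h_s-\sum_i(\pi_s)_i\|\le(k+1)\kappa$, provided $\tau$ is small. On $Z_0$, the barycenters of $\pi_s$ stay within $1$ of those of $\mathbf u$.

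*Step 4: local Nehari constraints.* For large $R'$, and for $w\in H^1$ and $\mathbf u\in X^k$, put
$$\chi_i=\chi\big((\cdot-\beta(u_i))/R'\big),\qquad n_i(w,\mathbf u)=DJ(\chi_iw)[\chi_iw].$$
Suppose that $d(\mathbf u)\ge R'$, $\|w-\sum u_i\|\le(k+1)\kappa$ and $n(w,\mathbf u)=0$. Let $\chi_0^2=1-\sum\chi_i^2$. The IMS localization formula and the inequality $1-\chi^{p+1}\le\frac{p+1}2(1-\chi^2)$ give
$$J(w)\ge\sum_{i=1}^kJ(\chi_iw)+\frac12\|\chi_0w\|^2-\frac12\int\chi_0^2|w|^{p+1}-\frac C{R'^2}.$$
For $\kappa$ small and $R'$ large, each $\chi_iw$ is nonzero, and $w$ is small in $L^{p+1}(\operatorname{supp}\chi_0)$. Then $J(\chi_iw)\ge c_0$ by (F2), and the two middle terms have nonnegative sum by the Hölder and Sobolev inequalities. So for large $R'$,
$$J(w)>kc_0-\varepsilon_1.\tag{18}$$

*Step 5: conclusion.* Define $F_s=(\pi_s,n(h_s,\pi_s)):Z\to X^k\times\mathbb R^k$, and let
$$\mathcal B=(\Delta_{R'}\times\mathbb R^k)\cup\big(X^k\times(\mathbb R^k\setminus\{0\})\big).$$
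By (18), $F_1(Z)\subset\mathcal B$.

We claim that $F_s(Z_0)\subset\mathcal B$ for large $R'$. If $d(\mathbf u)<R$, then $\pi_s\in\Delta_{R+2}$. If $t_i=1\pm\tau$ and $d(\pi_s)\ge R'$, then
$$n_i=(t_i^2-t_i^{p+1})\|u_i\|^2+o(1)\qquad\text{as }R'\to\infty,$$
uniformly, so $n_i$ has the sign of $1-t_i$. This proves the claim. It also shows that $F_{-1}$ is linearly homotopic, as a map of pairs, to
$$(Z,Z_0)\to(X^k\times\mathbb R^k,\mathcal B),\qquad(\mathbf u,\mathbf t)\mapsto(\mathbf u,\mathbf 1-\mathbf t).$$
This map is therefore zero in homology. By excision and the Künneth formula, the induced map is the one in (16), shifted by $k$ degrees. ∎

## 6. Proof of Theorem B

Suppose that there are no $k$-bump solutions for some $k>N$, so that (16) holds. We deduce that the ground states slide.

**Proposition 6.1.** *If (16) holds for some $k>N$ and an algebraically closed field $\mathbb F$, then $H_*(X;\mathbb F)$ is finite dimensional.*

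The use of direct products to detect finite generation goes back to Bieri and Eckmann [BE]. Finite generation of tensor powers under a diagonal action was studied by Bieri and Groves [BG].

We need the Hopkins–Neeman theorem [N]. Let $D,D'$ be bounded complexes of finitely generated projective modules over a commutative Noetherian ring, with $\operatorname{supp}H_*(D')\subset\operatorname{supp}H_*(D)$. The theorem says that, in the derived category, $D'$ is obtained from $D$ by finitely many shifts, mapping cones and passages to direct summands.

*Proof. Step 1: an algebraic form of (16).* The compact ANR $X/\Gamma$ is homotopy equivalent to a finite complex [W]. So $X$ is equivariantly homotopy equivalent to a free $\Gamma$-complex with finitely many orbits of cells. Let $C$ be its cellular chain complex. Then $D=C^{\otimes k}$ is a finite free complex over $\Lambda=\mathbb F[\Gamma^k]$, and a choice of basis assigns to each chain a support in $\Gamma^k$.

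Equivariant homotopies move barycenters by a bounded amount, and cells have bounded size. So (16) has the following meaning, where $\mathcal D=\{a\in\Gamma^k:a_i=a_j\text{ for some }i\ne j\}$. For every $R$ there is $R'$ such that each chain whose boundary is supported within $R$ of $\mathcal D$ is the sum of a boundary and a chain supported within $R'$ of $\mathcal D$.

Let $W=\Lambda^{\mathbb N}$ be the module of all sequences in $\Lambda$. For $A\subset\Gamma^k$, let $W(A)$ be the submodule of sequences whose supports all lie within a common finite distance of $A$. The preceding statement implies that $D\otimes_\Lambda(W/W(\mathcal D))$ is acyclic.

For a graph $G$ on $\{1,\dots,k\}$, let $A_G\subset\Gamma^k$ be the subgroup defined by $a_i=a_j$ for all edges $ij$ of $G$. Let $\mathsf K$ be the augmented chain complex of the simplex whose vertices are all the possible edges. It is acyclic, and its basis consists of all graphs, including the empty one. The subcomplex
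$$\check W=\bigoplus_GW(A_G)\otimes[G]\ \subset\ W\otimes_{\mathbb F}\mathsf K$$
is a resolution of $W/W(\mathcal D)$. Indeed, fix $R$ and $a\in\Gamma^k$. The graphs whose edges all satisfy $|a_i-a_j|\le R$ span an acyclic complex, unless there is no such edge. Now take the sum over $a$, the countable product, and the union over $R$. All three operations are exact.

For a subgroup $A$ we have $W(A)=\Lambda\otimes_{\mathbb F[A]}\mathbb F[A]^{\mathbb N}$. Since $\mathbb F[A]$ is Noetherian, for every $\Lambda$-module $M$ we get
$$M\otimes_\Lambda W(A)=\{\text{sequences contained in a finitely generated }\mathbb F[A]\text{-submodule of }M\}.\tag{19}$$
In particular $W(A)$ is flat.

Thus $D\otimes_\Lambda\check W$ is acyclic. Let $\mathcal S\subset(\mathbb F^*)^N$ be the support of the finitely generated $\mathbb F[\Gamma]$-module $H_*(X)$. Then $H_*(D)=H_*(X)^{\otimes k}$ has support $\mathcal S^k$. Every finitely generated $\Lambda$-module has a finite projective resolution, so the Hopkins–Neeman theorem gives:
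$$M\otimes_\Lambda\check W\text{ is acyclic for every finitely generated }M\text{ supported in }\mathcal S^k.\tag{20}$$

*Step 2: restriction to a curve.* Suppose that $H_*(X)$ is infinite dimensional. Then $\dim\mathcal S\ge1$. Since $k>N$, some fiber of the multiplication map $\mathcal S^k\to(\mathbb F^*)^N$ contains a closed irreducible curve.

Let $M$ be the coordinate ring of the normalization of this curve. Then (20) applies to $M$. Let $\overline{\mathcal C}$ be the smooth projective model, and let $E\subset\overline{\mathcal C}$ be the finite nonempty set of points at infinity.

For $e\in E$, the order of vanishing at $e$ of the monomials defines a homomorphism $\xi_e:\Gamma^k\to\mathbb Z$. It is nonzero because $e$ lies at infinity. It vanishes on the diagonal copy of $\Gamma$ because the curve lies in a fiber.

For a subgroup $A$, let $E_A=\{e\in E:\xi_e|_A=0\}$. We claim that a subset of $M$ lies in a finitely generated $\mathbb F[A]$-submodule if and only if its pole orders at the points of $E_A$ are bounded. Necessity is clear. For sufficiency, note that $\overline{\mathcal C}\setminus(E\setminus E_A)$ is exactly the set on which all monomials in $A$ are regular. Its map to $\operatorname{Spec}\mathbb F[A]$ is therefore proper, and the sections of any line bundle on it form a finitely generated $\mathbb F[A]$-module.

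Let $Q_e\ne0$ be the space of sequences of rational functions on $\overline{\mathcal C}$, modulo the sequences with bounded pole order at $e$. By Riemann–Roch, principal parts at $E$ can be prescribed up to poles of a fixed order. So $M^{\mathbb N}\to\bigoplus_eQ_e$ is onto. With (19) and the claim, this gives
$$(M^{\mathbb N}\otimes_{\mathbb F}\mathsf K)\big/(M\otimes_\Lambda\check W)\ \cong\ \bigoplus_{e\in E}Q_e\otimes_{\mathbb F}(\mathsf K/\mathsf L_e),$$
where $\mathsf L_e\subset\mathsf K$ is the subcomplex spanned by the graphs $G$ with $\xi_e|_{A_G}\ne0$. By (20), every $\mathsf L_e$ is acyclic.

*Step 3: $\mathsf L_e$ is not acyclic.* If $k=2$, then $\mathsf L_e$ is spanned by the empty graph alone and is not acyclic. Let $k\ge3$.

Write $\xi_e(a)=\sum\xi_i\cdot a_i$, so that $\sum\xi_i=0$. Then $\xi_e|_{A_G}=0$ exactly when the $\xi_i$ sum to zero on each component of $G$. For generic $\nu\in\mathbb R^N$, the numbers $\lambda_i=\xi_i\cdot\nu$ have the same vanishing subsums. Relabel so that $\lambda_1\le\dots\le\lambda_k$, and consider the affine space
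$$\mathbb E=\Big\{y\in\mathbb R^k:\ y_1=0,\ \sum\lambda_iy_i=1\Big\}$$
of dimension $k-2$. The convex sets $\mathbb E\cap\{y_i=y_j\}$, $ij\in G$, have a common point exactly when $\xi_e|_{A_G}\ne0$. By the nerve theorem, $\mathsf L_e$ computes the reduced homology of the union $\mathcal U$ of all the sets $\mathbb E\cap\{y_i=y_j\}$.

Summation by parts gives
$$\sum_i\lambda_iy_i=\sum_{j<k}(y_{j+1}-y_j)\sum_{i>j}\lambda_i,$$
and every inner sum is positive. So $\mathbb E\cap\{y_1<\dots<y_k\}$ is a bounded open simplex, disjoint from $\mathcal U$, whose boundary lies in $\mathcal U$. Radial projection retracts $\mathcal U$ onto this boundary. Hence $\tilde H_{k-3}(\mathcal U)\ne0$, which contradicts Step 2. ∎

By extension of scalars, $H_*(X;\mathbb F)$ is finite dimensional for every field. The next lemma completes the proof of Theorem B.

**Lemma 6.2.** *If $H_*(X;\mathbb F_2)$ is finite dimensional, then $\beta(X)=\mathbb R^N$ and $\dim X\ge N$.*

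*Proof.* All coefficients are in $\mathbb F_2$. We construct an augmentation preserving chain map $\sigma$ from the cubical chain complex of $\mathbb R^N$ to the singular complex of $X$, equivariant under a subgroup $\Gamma'\subset\Gamma$ of finite index. On vertices, use the translates of one ground state.

Suppose that $\sigma$ is defined up to dimension $j$. The assignment $c\mapsto[\sigma(\partial c)]$ on $(j+1)$-cubes is a cocycle, and defines a class in $H^{j+1}(\Gamma';\tilde H_j(X))$. The group $\tilde H_j(X)$ is finite, so after shrinking $\Gamma'$ we may assume that $\Gamma'$ acts trivially on it. Restriction to $2\Gamma'$ then kills the class, since the cohomology of a torus is generated in degree one. Replace $\Gamma'$ by $2\Gamma'$. After changing $\sigma$ on the $j$-cubes by reduced cycles, we can extend it equivariantly to dimension $j+1$.

The composite $\beta_*\sigma$ is an augmentation preserving map between free resolutions of $\mathbb F_2$ over $\mathbb F_2[\Gamma']$, so it is an equivariant chain homotopy equivalence. Hence
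$$\beta_*:H_N(X/\Gamma')\to H_N(\mathbb R^N/\Gamma')=\mathbb F_2$$
is onto. So $\beta$ omits no point, and the locally triangulable space $X$ has dimension at least $N$. ∎

## 7. Proofs of the corollaries

*Proof of Corollary D.* If $V$ is constant, the other two statements fail. Let $V$ be nonconstant. By Theorem A, $\mathcal P$ is discrete. So the ground states do not slide, and Theorem B gives $k$-bump solutions for all $k\ge2$.

By (F1), for $c<2c_0$ the set $\mathcal P\cap\{J\le c\}$ is compact modulo $\mathbb Z$, hence finite modulo $\mathbb Z$. Sign-changing solutions have energy at least $2c_0$, by (F2) applied to their positive and negative parts. So (CR) holds. The last assertion follows from discreteness and Theorem C. ∎

*Proof of Corollary E.* We use Fourier rearrangement, as in [LS]. Let $u\in X$, and let $\hat u(\xi,x'')$ be its Fourier transform in $x'$. By the exponential decay of $u$ and $\nabla u$, it is $C^1$, and it is real analytic in $\xi$. Also $\hat u(0,x'')>0$.

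Let $u^\sharp$ be the real function with Fourier transform $|\hat u|$. Then
$$\int|\nabla u^\sharp|^2\le\int|\nabla u|^2,\qquad\int V(u^\sharp)^2\le\int Vu^2,\qquad\|u^\sharp\|_4\ge\|u\|_4 .$$
These follow, respectively, from $|\nabla_{x''}|\hat u||\le|\nabla_{x''}\hat u|$, from $V_n\ge0$, and from $|\hat u*\hat u|\le|\hat u|*|\hat u|$. By (F2), all three are equalities.

Equality in the third shows that, for each $x''$, the phase of $\hat u$ is additive near $\xi=0$. So it equals $-\xi\cdot y(x'')$ there, where $y(x'')$ is the center of mass of $u(\cdot,x'')$, a $C^1$ function of $x''$. By analyticity, $e^{i\xi\cdot y}\hat u$ is real for all $\xi$.

Equality in the first then forces $y$ to be constant. Thus $u$ is even in $x'$ about $y$, and $y$ is the $x'$-component of $\beta(u)$.

Choose $n\neq0$ and $x''$ with $V_n(x'')>0$. Equality in the second gives $\hat u(\xi,x'')\,\overline{\hat u(\xi+2\pi n,x'')}\ge0$, and by analyticity this product is nonzero for almost every $\xi$. So $e^{2\pi in\cdot y}$ is real, that is, $2n\cdot y\in\mathbb Z$. Hence $\beta(X)\ne\mathbb R^N$, and Theorem B applies. ∎
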